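# Invariant Tori of the Nonlinear Schrödinger Equation with Arbitrary Finite Support and with Infinitely Many Frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set of Fourier modes carries quasi-periodic solutions of the Schrödinger equation on $\mathbb T^d$ with nonlinearity $|u|^{2p}u$, for all $d$ and $p$. No geometric or genericity condition is imposed on the modes, and the mass need not be small. For $d\ge2$ the resulting tori are limits of infinite dimensional invariant tori. The equation has no external parameters.

**Contents**

1. Introduction and statement of the theorems
2. The linearized operator
3. The Newton scheme
4. Extraction of parameters
5. Proof of Theorem 1
6. Proof of Theorem 2

## 1. Introduction and statement of the theorems

We study the equation
$$i\partial_tu=-\Delta u+|u|^{2p}u,\qquad x\in\mathbb T^d,\quad p\in\mathbb N,\ p\ge1.\tag{1.1}$$
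The question is from which sets of modes $\{j_0,\dots,j_b\}\subset\mathbb Z^d$ the linear solutions $\sum a_ke^{i(j_k\cdot x-|j_k|^2t)}$ continue to quasi-periodic solutions of (1.1).

Wang [W1, Theorem 1] gives a continuation for most small amplitudes under two conditions on the modes, called non intersection and non spiral. The later theorems of Wang [W2] and of C. and M. Procesi [PP1, PP2] cover all $d$ and $p$ for generic modes, which must avoid a large algebraic variety. See also [B1, GXY] for the cubic equation in two dimensions. For $d=p=1$ no condition is needed [KP].

We remove all conditions on the modes. For $a_0>0$ and $j\ne0$ put
$$\mu=pa_0^{2p},\qquad \Omega_j=\sqrt{|j|^4+2\mu|j|^2},\qquad \beta_j=\frac{\Omega_j-|j|^2}{\Omega_j+|j|^2}.$$
For functions on $\mathbb T^b$, identified with their Fourier coefficients, let $\|f\|_\rho=\sum|f_n|e^{\rho|n|^{1/2}}$, where $|n|$ is the sup norm. Integrals over tori are normalized.

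**Theorem 1.** *Let $d,p,b\ge1$, and let $j_0,\dots,j_b$ be any distinct points of $\mathbb Z^d$. Let $a_0>0$ be transcendental and $\epsilon>0$. There exist $\rho>0$, amplitudes $0<a_k<\epsilon a_{k-1}$ $(1\le k\le b)$, and a compact set $\mathcal G\subset\mathbb R^b$ of positive measure, consisting of rationally independent vectors, with the following property. For each $\nu\in\mathcal G$, (1.1) has a solution of mass $a_0^2$,*
$$u=e^{i(j_0\cdot x-\omega_0t+\psi(\phi))}\,\mathcal U(\phi),\qquad \phi_k=(j_k-j_0)\cdot x-\nu_kt .$$
*Here $\psi(\phi)$ is real and independent of $x$, $\|\psi\|_\rho\le\epsilon$, $\|\mathcal U-a_0\|_\rho\le\epsilon a_0$, and for $1\le k\le b$*
$$\big\|\partial_{\phi_k}\big[\mathcal U-a_k(e^{i\phi_k}-\beta_{j_k-j_0}e^{-i\phi_k})\big]\big\|_\rho\le\epsilon a_k,\tag{1.2}$$
$$|\omega_0-|j_0|^2-a_0^{2p}|\le\epsilon,\qquad|\nu_k-2j_0\cdot(j_k-j_0)-\Omega_{j_k-j_0}|\le\epsilon .$$

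*Remark.* For small $a_0$ take $\epsilon=a_0^{2p}$ and $\omega_k=\omega_0+\nu_k$. Then
$$u=\sum_{k=0}^ba_ke^{i(j_k\cdot x-\omega_kt)}+O(a_0^{2p+1}),\qquad\omega_k=|j_k|^2+O(a_0^{2p}).$$
Estimate (1.2) says more: each mode, however small, dominates the part of $\mathcal U$ that depends on its own angle.

Shifting $\phi$ and the overall phase sweeps out an invariant torus $\mathcal T_\nu$ of dimension $b+1$.

**Theorem 2.** *Let $d\ge2$ and $p\ge1$. Each $\mathcal T_\nu$ is a Hausdorff limit, in the norm $\sum|\hat u(j)|e^{|j|^{1/3}}$, of embedded copies of $\mathbb T^{\mathbb N}$ invariant under (1.1). On each of them the flow is linear, with frequencies $(\omega_0',\nu_1',\nu_2',\dots)$, and the $\nu'_k$ are rationally independent. In particular (1.1) has almost periodic solutions which are not quasi-periodic.*

*Remark.* On the circle, and in the presence of a cubic term, infinite dimensional tori without external parameters were constructed by Bernier, Grébert and Robert [BGR]. Full dimensional ones were constructed by Bernier and Procesi [BP]. If the $j_k-j_0$ span $\mathbb R^d$, our solutions do not come from a lower dimension. We know of no earlier result of this kind for (1.1) with $d\geq2$.

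The amplitudes in Theorem 1 have different sizes. The next statement shows that, for general modes, no theorem can hold for most small amplitudes.

**Theorem 3.** *Let $d\ge2$, $(j_0,j_1,j_2)=(0,e_1,e_2)$, $a_k>0$ and $\epsilon\le1$. Suppose a global solution stays uniformly within $\epsilon|a|$ of $\sum a_ke^{i(j_k\cdot x-\omega_kt)}$, where $|\omega_k-|j_k|^2|\le C|a|^{2p}$. Then $a_0a_1a_2\le C'\epsilon|a|^3$, with $C'=C'(C,p)$.*

*Proof.* Put $\omega_*=\omega_1+\omega_2-\omega_0=2+O(|a|^{2p})$. Average (1.1) against $e^{-i((e_1+e_2)\cdot x-\omega_*t)}$ over space and over long times. The linear terms give $O(\epsilon|a|^{2p+1})$. The nonlinearity of the approximating sum has nonnegative coefficients. So the nonlinear term has real part at least $|a|^{2p-2}a_0a_1a_2-O(\epsilon|a|^{2p+1})$. $\square$

For generic modes, [W2, PP1, PP2] give more in other respects, namely large relative measure or reducibility. Our solutions are Gevrey, and we do not prove linear stability. The modes added in Theorem 2 are very sparse, so full dimensional tori for $d\ge2$ are not obtained.

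*A sketch of the proofs.* We expand at the plane wave with mode $j_0$, as Faou, Gauckler and Lubich [FGL] do. Modes on a common sphere about $j_0$ remain resonant, and the quartic normal form is in general not integrable. However, its coefficients are algebraic in $\mu$, and as $\mu\to\infty$ it becomes diagonal, as for KdV [KaP]. Every nondegeneracy condition that we need can be checked in this limit, and therefore holds for all transcendental $\mu$. Separating the amplitudes then makes the problem perturbative.

For Theorem 2 we add very small modes successively, following [B3, P, BGR]. We do not know that a single new mode has nonzero twist. We offer two high modes at once, and show that one of them, or the pair, does.

The small divisors are treated by the method of Craig, Wayne and Bourgain [CW, B1, B2]. The separation of singular sites, the use of Cartan's estimate and the elimination of frequencies along steep curves come from [B2]. Counting resonant intervals, and imposing the conditions on the final approximation, come from [BB, BCP]. We give proofs because we need a weaker transversality hypothesis and additional uniformity.

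## 2. The linearized operator

*The setting.* Let $\mathcal Z=-\mathcal Z\subset\mathbb Z^d\setminus\{0\}$ contain $j_1,\dots,j_b$, and put $Jn=\sum n_kj_k$. Consider
$$i\dot z_j=\partial H/\partial\bar z_j,\qquad H=\sum_{j\in\mathcal Z}\lambda_j|z_j|^2+P(z,\bar z).\tag{2.1}$$
We assume that $P$ is real and invariant under conjugation and under the translations $z_j\mapsto e^{ij\cdot x}z_j$. We also assume that it is analytic near the torus $\{|z_{j_k}|=1,\ \text{other }z_j=0\}$, and that on this torus each partial derivative of order $r$ is at most $C'C^rr!$.

For a real sequence $U$ on $\{n:Jn\in\mathcal Z\}$ put $z_j(\phi)=\sum_{Jn=j}U_ne^{in\cdot\phi}$. Then $z(\phi-\omega t)$ solves (2.1) if and only if
$$F_n(U,\omega):=(\lambda_{Jn}-n\cdot\omega)U_n+\mathcal N_n(U)=0,\tag{2.2}$$
where $\mathcal N_n$ is the $n$th Fourier coefficient of $\partial_{\bar z_{Jn}}P(z(\phi))$.

Write $z_j^+=z_j$ and $z_j^-=\bar z_{-j}$. For $j\in\mathbb Z^d$ and $\theta\in\mathbb R$ define, on the sites $(n,\pm)$ with $j+Jn\in\mathcal Z$, the real symmetric operator
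$$T^j(\theta)=\operatorname{diag}\big(\lambda_{\pm(j+Jn)}\mp(\theta+n\cdot\omega)\big)+A^j=T^j(0)-\theta\sigma_3 .$$
Here $A^j((n,s),(n',s'))$ is the Fourier coefficient at $n-n'$ of $\partial^2P/\partial z^{-s}_{-j-Jn}\partial z^{s'}_{j+Jn'}$ along $z(\phi)$. Moving the origin to $n$ replaces $(j,\theta)$ by $(j+Jn,\theta+n\cdot\omega)$.

Put $\|A\|_\rho=\sum_ke^{\rho|k|^{1/2}}\sup_{j,n}|A^j(n+k,n)|$. In the Taylor expansion of $P$ the indices $n$ determine the indices $j$, so each term is dominated by a convolution. Hence $\mathcal N$ and $A$ are bounded analytic functions on a ball $\|U-\sum_k\mathbf 1_{e_k}\|_\rho<r_0$, for $0\le\rho\le1$. The radius does not depend on $C'$. Radius and bounds are unchanged when further columns are appended to $J$. All $U$ below lie in a smaller ball.

In this section $\rho>0$, and we assume that for some $0<\gamma\le1$
$$|\gamma\lambda_j-|j|^2|\le C,\qquad|\gamma\omega|\le C.\tag{2.3}$$
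All estimates are uniform in $\gamma$.

Let $Q_M=\{|n|\le M\}$. Let $\ell_M(j,\theta)$ be the minimum of $\|T^j(\theta)u\|_{\ell^2}$ over unit vectors supported in $Q_M$. Call $(j,\theta)$ *$(M,K,\tau)$-regular* if
$$|u(0,\pm)|\le K\max_{Q_M}|T^j(\theta)u|+\tau\|u\|_\infty\quad\text{for all bounded }u.$$
A site $n$ is regular if $(j+Jn,\theta+n\cdot\omega)$ is. Three facts are immediate.

- A site whose diagonal entries are large enough is $(0,1,\frac14)$-regular.
- Perturbing the rows in $Q_M$ by $\varepsilon$ in $\ell^1$ increases $\tau$ by at most $K\varepsilon$.
- If $u$ has finite support consisting of $(M,K,\frac12)$-regular sites, then
$$\|u\|_\infty\le2K\|Tu\|_\infty.\tag{2.4}$$

**Lemma 2.1** ([B2, Lemma 19.10]). *For large $B$ there is a partition of $\mathbb Z^d$ into sets of diameter less than $B^{C(d)}$ such that $|j-j'|+||j|^2-|j'|^2|>B$ whenever $j,j'$ lie in different sets.*

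**Lemma 2.2.** *There is $C_0=C_0(d)\ge10$ with the following property. Suppose the sites of $Q_N\setminus X$ are $(M,K,\frac12)$-regular, $K\ge1$, and each fibre of $J$ contains at most $q$ points of $X$. Suppose $\ell_N(j,\theta)\ge t$, where $t\le1$. If $Y=M+q+\log(K/t)$ is large and $N\ge Y^{C_0}$, then $(j,\theta)$ is $(N,N^{b+1}K/t,\frac14)$-regular.*

*Proof.* Put $B=Y^{10}$ and $f=\max_{Q_N}|Tu|$. At a regular site $n\in Q_{N-M}$, apply the definition to $u$ cut off to $n+Q_{2\sqrt B}$:
$$|u(n)|\le Kf+\tfrac12\max_{n+Q_{2\sqrt B}}|u|+CKe^{-\rho B^{1/4}}\|u\|_\infty .$$
Iterating $\sqrt B/2$ times gives
$$|u(n)|\le2Kf+e^{-Y^2}\|u\|_\infty\quad\text{if }n\in Q_{N-2B},\ \operatorname{dist}(n,X)>B.\tag{2.5}$$

We may assume that each $n\in X$ has a bounded diagonal entry, so that $|j+Jn|^2=\gamma|\theta+n\cdot\omega|+O(1)$. Let $X_0$ consist of $0$ and the points reached from it by chains in $X$ with steps at most $10B$. By (2.3) and Lemma 2.1, $j+Jn$ takes at most $B^{C(d)}$ values on $X_0$. So $|X_0|\le qB^{C(d)}$. For $C_0$ large, the $5B$-neighbourhood $\Lambda$ of $X_0$ lies in $Q_{N/2}$, and $|\Lambda|\le Y^C$.

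Now $T(1_\Lambda u)=1_\Lambda Tu+[A,1_\Lambda]u$. Entries of the commutator of range at most $B$ involve only sites where (2.5) holds. The others contribute $C|\Lambda|e^{-\rho\sqrt B}\|u\|_\infty$. Hence
$$t|u(0)|\le\|T(1_\Lambda u)\|_{\ell^2}\le C|\Lambda|(Kf+e^{-Y^2}\|u\|_\infty).\qquad\square$$

**Lemma 2.3.** *Let $M$ be large, $|j|\ge M^2$, and let $H_M$ be the compression of $T^j(0)$ to $Q_M$. There are at most $CM^b$ real numbers $\theta_k$, uniformly Lipschitz in $H_M$, with $\ell_M(j,\theta)\ge c\min_k|\theta-\theta_k|$.*

*Proof.* By (2.3), $H_M=\Lambda(1+O(1/M))$ with $\Lambda=|j|^2/\gamma$. Let $1/\theta_k$ be the eigenvalues of $H_M^{-1/2}\sigma_3H_M^{-1/2}$, so that $|\theta_k|\asymp\Lambda$. Factoring $H_M^{1/2}$ out of both sides of $H_M-\theta\sigma_3$ gives the lower bound. By min-max, a change $\varepsilon$ of $H_M$ changes $1/\theta_k$ by $O(\varepsilon\Lambda^{-2})$. $\square$

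A *scale* is a power of 2. Fix $\sigma=1/(2C_0)$ and put
$$t_M=e^{-M^\sigma},\qquad\mathfrak m(n)=\exp\sqrt{\log(2+|n|)}.$$
We use two conditions, with constants $\Gamma\ge b$ and $\tau$.

- **(DC)** $|n\cdot\omega|\ge\Gamma^{-1}|n|^{-\Gamma}$ for $0\ne n\in\ker J$.
- **(R$_M$)** For every $j$, the pair $(j,\theta)$ is $(M,t_M^{-2},\tau)$-regular for all $\theta$ outside $M^\Gamma$ closed intervals of length $\exp(-M^{1/\Gamma})$.

A map is *of class $\mathcal D$* if, for every $\varsigma>0$, its derivatives of order $r\ge1$ are bounded by $C_\varsigma^{r}r!\exp(r^{1+\varsigma})$. These weights are log-convex and stable under differentiation. So $\mathcal D$ is preserved by composition with analytic maps (Faà di Bruno's formula) and by the finite dimensional implicit function theorem [K].

**Proposition 2.4.** *Let $\xi\mapsto(U,\omega)$ be of class $\mathcal D$ on a cube of side at most 1. Assume:*

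**(T)** *if $|Jn|\le c|n|$, then for some $i$, $|\partial_{\xi_i}(n\cdot\omega)|\ge c|n|$ on the cube.*

*Let $N_1$ be a large scale. Let $G$ be a compact set of $\xi$ on which (DC) holds for $|n|\le N_1$, and (R$_M$) holds with $\tau=\frac12$ for $\Gamma\le M\le N_1$. For each scale $N\ge N_1$, let a list of at most $N^{b+3}$ pairs $(j,f)$ be given, where $|\partial_{\xi_i}f|\ge\sqrt N$ on the cube for some $i=i(f)$.*

*Then the following hold outside a subset of $G$ whose measure tends to 0 as $N_1\to\infty$, uniformly in $G$ and in the lists.*

*(a) (DC) holds for all $n$, and (R$_N$) holds for all $N>N_1$, with $\tau=\frac14$ and a larger $\Gamma$.*

*(b) Each listed pair $(j,f(\xi))$ is $(\mathfrak m(N),e^{\mathfrak m(N)},\frac14)$-regular.*

*(c) Each site $|n|\ge N_1$ of $T^0(0)$ is $(\mathfrak m(n),e^{\mathfrak m(n)},\frac14)$-regular.*

*Proof.* By (T), imposing (DC) for all $n$ costs measure $O(1/N_1)$. Fix $0<\kappa<\min(\frac1{2\Gamma},\frac{\sigma^2}{6b+2})$. Given $N$, let $M$ and $R$ be the least scales above $(\log N)^{2/\kappa}$ and $N^{\sigma/(6b+2)}$. We prove by induction, for all large scales $N$ and all $j$:

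- **(L$_N$)** $\operatorname{meas}\{\theta:\ell_N(j,\theta)<t_N\}\le e^{-N^\kappa}$.
- **(D$_N$)** If $\ell_N(j,\theta)\ge t_N/4$, then $(j,\theta)$ is $(N,t_N^{-2},\frac14)$-regular.

Put $B_N(\theta)=T^j(\theta)1_{Q_N}$. The boundary points of the set in (L$_N$) are roots of $\det(B_N^TB_N-t_N^2)$, a monic polynomial in $\theta$ of degree $O(N^b)$. So (L$_N$) and (D$_N$) give (R$_N$), with intervals of length $e^{-N^\kappa}$.

*Step 1: (D$_N$) and the initial scales.* Since $e^{-M^\kappa}\le N^{-\log N}$, (DC) and (R$_M$) show that each fibre of $J$ in $Q_N$ has at most $M^C$ irregular sites. Lemma 2.2 gives (D$_N$). For $N\le N_1$, (L$_N$) follows from (2.4) and (R$_{M'}$), where $M'$ is the least scale above $\sqrt N$.

*Step 2: excision at scale $N\geq N_1$.* Fix a line parallel to a coordinate axis, with parameter $s$. We claim there is a set $\mathcal E$ of measure at most $R^{-1/2}$, and for each $j$ at most $N$ functions $\theta_{j,k}$, each $R$-Lipschitz on its domain, such that
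$$s\notin\mathcal E,\ \ (\mathrm L_M)\text{ at }s,\ \ \ell_M(j,\theta)<t_M/2\quad\Longrightarrow\quad\min_k|\theta-\theta_{j,k}(s)|\le e^{-M^\kappa}.\tag{2.6}$$
For $|j|\ge M^2$ this is Lemma 2.3.

For $|j|<M^2$, cut the line into $N^{o(1)}$ intervals of length $\exp(-2M^{\kappa/4})$. On each, $B_M$ is within $e^{-M}$ of its Taylor polynomial $\tilde B$ of degree $M$ in $s$. By (L$_M$) and continuity in $\theta$, any $\theta$ as in (2.6) is within $e^{-M^\kappa}$ of a real root of $\det(\tilde B^T\tilde B-(3t_M/4)^2)$.

This polynomial in $(s,\theta)$ has degree at most $M^C$ and is monic in $\theta$. By Bézout's theorem, off finitely many vertical lines its real zero set consists of $M^C$ graphs of continuous monotone functions. Their values stay within $O(1)$ of the zeros of the diagonal entries, hence in a set of measure $CM^{b+1}$. This bounds their variation. By the maximal inequality each is $R$-Lipschitz off a set of measure $CM^{b+1}/R$. Summation proves the claim.

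Apply (2.6) to a listed pair, along its steep direction. Each graph excludes measure $O(e^{-M^\kappa})$. With (D$_M$) this proves (b). For (c), apply the same argument to the pairs $(Jn,n\cdot\omega)$ with $N\le|n|<2N$ and $|Jn|\le c|n|$. The other sites have large diagonal entries.

We also exclude double resonances:
$$\max\big(\ell_M(j,\theta),\ \ell_M(j+Jn,\theta+n\cdot\omega)\big)\ge t_M/2\tag{2.7}$$
for all $\theta$, all $|j|\le R^2$ and all $R^3\le|n|\le2N$. If (2.7) fails, then (2.3) gives $|Jn|\le C(R^2+|n|^{1/2})\le c|n|$. By (T), $n\cdot\omega$ has slope at least $cR^3$ in a coordinate direction. By (2.6) it lies within $2e^{-M^\kappa}$ of one of the $2R$-Lipschitz functions $\theta_{j+Jn,k'}-\theta_{j,k}$.

Altogether we remove measure $CR^{-1/2}+N^Ce^{-M^\kappa}$, which is summable over the scales.

*Step 3: (L$_N$) for $N>N_1$.* Call $n\in Q_N$ low if $|j+Jn|\le R^2$. By Lemma 2.3, outside a set of $\theta$ of measure $N^Ct_R\ll e^{-N^\kappa}$, all other sites have $\ell_R\ge t_R$. If moreover all low sites have $\ell_M\ge t_M/4$, then (D$_M$), (D$_R$) and (2.4) give $\ell_N\ge t_R^3$.

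Cover $\{\ell_N<1\}$ by intervals of length $t_M^3$ and total length $O(N^b)$. It remains to treat an interval $I$ in which some low site has $\ell_M<t_M/4$ somewhere. By (R$_R$) and (2.4) there is $\theta_0\in I$ with $\ell_N\ge t_R^3$. By (2.7), all but $CR^{3b}$ sites of $Q_N$ are regular at scale $M$ for $\theta_0$. Let $S=(B_N^TB_N)^{1/2}(\theta_0)$. By (2.4) and min-max, all but $CR^{3b}$ eigenvalues of $S$ exceed $N^{-b}t_M^2$.

Hence, for complex $|\zeta|\le10t_M^3$, the matrix
$$\mathcal M(\zeta)=S^{-1}(B_N^TB_N)(\theta_0+\zeta)S^{-1}$$
is the sum of the identity, a matrix of norm at most $N^{-2b}$, and a matrix of rank $O(R^{3b})$ and norm at most $t_R^{-6}$. With $Y=R^{3b+1}$ we get
$$\det\mathcal M(0)=1,\qquad|\det\mathcal M|\le e^Y,\qquad\|\mathcal M^{-1}\|\le e^Y/|\det\mathcal M|.$$

Cartan's estimate [L, Lecture 11] states that if $f$ is analytic, $f(0)=1$ and $|f|\le e^Y$ on $|\zeta|\le10$, then $\log|f|\ge-CYh$ on $[-1,1]$ outside measure $Ce^{-h}$, for $h\ge1$. Take $h=2N^\kappa$. Outside a fraction $Ce^{-2N^\kappa}$ of $I$ we obtain $\ell_N^2\ge t_R^6e^{-CYN^\kappa}\ge t_N^2$. This proves (L$_N$). $\square$

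## 3. The Newton scheme

Let $E$ be a finite, possibly empty, set of indices $n$. We regard $\zeta=(\omega,U|_E)$ as a parameter. In this section $F$ denotes the equations (2.2) off $E$, and $L$ is their derivative in the unknowns off $E$. The matrix $L$ is symmetric. We write $D=\operatorname{diag}(\lambda_{Jn}-n\cdot\omega)$.

Call $n\notin E$ *$(\Gamma,\tau)$-solvable* if, with $M=\Gamma\mathfrak m(n)$, there is $g_n$ supported in $\{n':||n'|-|n||\le M\}$ such that
$$\|g_n\|_0\le e^M,\qquad\|Lg_n-\mathbf 1_n\|_0\le\tau .$$
The full derivative of (2.2) is the restriction of $T^0(0)$ to vectors with $u(n,-)=u(-n,+)$. So, by the Hahn–Banach theorem, the sites in Proposition 2.4(c) are $(\Gamma,\frac14)$-solvable once they are far from $E$.

**Proposition 3.1.** *Given $\rho$ and $\Gamma$, there is $\varepsilon_*>0$ with the following property. If $\|F(U_*,\zeta_*)\|_\rho\le\varepsilon_*$, there is a map $U(\zeta)$ on the cube $|\zeta-\zeta_*|\le\varepsilon_*$ such that $U$ and $F(U(\cdot),\cdot)$ are of class $\mathcal D$ in $\|\cdot\|_{\rho/2}$, and:*

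*(a) If all sites are $(\Gamma,\frac12)$-solvable at $(U(\zeta),\zeta)$, then $F(U(\cdot),\cdot)$ vanishes to infinite order at $\zeta$.*

*(b) Suppose $\|V-U_*\|_\rho\le\varepsilon_*$, $\|F(V,\zeta)\|_\rho\le\varepsilon\le\varepsilon_*$, and the sites $|n|\le N$ are $(\Gamma,\frac12)$-solvable at $(V,\zeta)$. Then $U(\zeta)-V$, and each derivative of $F(U(\cdot),\cdot)$ at $\zeta$, is $O((\varepsilon+e^{-N^{1/3}})^{1/8})$ in $\|\cdot\|_{\rho/4}$.*

*The constants do not depend on the sizes of $J$, $\lambda$ or $\omega$.*

*Proof.* For $k\ge k_0-1$, with $k_0$ large, put
$$N_k=2^k,\quad M_k=\Gamma\mathfrak m(2N_k),\quad\varepsilon_k=e^{-N_k^{1/3}},\quad\rho_k=\tfrac\rho2+\tfrac1k,\quad r_k=\varepsilon_*2^{-k}e^{-4M_k}.$$
Take $\varepsilon_*\ll\varepsilon_{k_0}$, let $G_{k_0-1}$ be the cube, and let $U_{k_0}=U_*$.

Suppose $U_k$ is analytic on the complex $r_{k-1}$-neighbourhood of $G_{k-1}$, with $\|F(U_k)\|_{\rho_k}\le\varepsilon_k$. Let $G_k\subset G_{k-1}$ be the set where the sites $|n|\le2N_k$ are $(\Gamma,\frac23)$-solvable at $U_k$. By Cauchy's estimate for the earlier corrections, $L1_{Q_{3N_k}}$ varies by $O(e^{-4M_k})$ within distance $r_k$ of a point of $G_k$. There these sites are $(\Gamma,\frac34)$-solvable. We work on this neighbourhood and write $N,M$ for $N_k,M_k$.

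We first find an approximate solution of $Lh=-F$. Let $\mathcal K$ and $\mathcal R$ have columns $g_n$ and $\mathbf 1_n-Lg_n$ for $|n|\le N$, and zero columns otherwise. Let $\rho'=(\rho_k+\rho_{k+1})/2$. On $\ell^1$ with the submultiplicative weight $\exp\min(N^{-1/4}|n|,\rho'|n|^{1/2})$,
$$\|\mathcal R\|\le\tfrac34e^{N^{-1/8}}+Ce^{2M-(\rho_k-\rho')N^{1/16}}\le\tfrac45 .$$
This follows by splitting each column at $||n'|-|n||=N^{1/8}$. The weight differs from that of $\|\cdot\|_{\rho'}$ by a factor at most $e^{N^{1/4}}$. So $h^*=-\mathcal K(1-\mathcal R)^{-1}F$ satisfies
$$\|h^*\|_{\rho'}\le e^{2N^{1/4}}\varepsilon_k,\qquad f:=F+Lh^*=1_{|n|>N}(1-\mathcal R)^{-1}F,\qquad\|f\|_{\rho'}\le1.$$

To obtain a correction analytic in $\zeta$ we use least squares. Let $B=L1_{Q_{N+M}}$ and $B^+=(B^TB)^{-1}B^T$. Solvability and symmetry give $\|u\|_\infty\le4e^M\|Bu\|_\infty$. Hence $\|B^+\|\le2e^{2M}$ and $\|BB^+\|\le2$ on $\ell^2$, first for real $\zeta$ and then by perturbation. Put $h_k=-B^+F$. Then
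$$h_k=h^*-B^+f,\qquad F+Lh_k=f-BB^+f .$$
We have $\|f\|_{\ell^2}\le e^{-\rho'\sqrt N}$, and outside $Q_{N+M}$ we have $BB^+f=(L-D)B^+f$. So $f$, $B^+f$ and $BB^+f$ are $O(e^{-N^{2/5}})$ in $\|\cdot\|_{\rho_{k+1}}$. In this norm $h_k$ and $Dh_k$ are at most $\varepsilon_k^{0.9}$, and $U_{k+1}=U_k+h_k$ has error at most $\varepsilon_{k+1}$.

Choose cutoffs $\chi_k$, equal to 1 near $G_k$ and supported in its $r_k/2$-neighbourhood, with derivatives of order $r$ bounded by $(C/r_k)^rr!^2$. Put $U=U_*+\sum\chi_kh_k$. Since $\log(1/r_k)=N_k^{o(1)}$, both $U$ and $F(U(\cdot),\cdot)$ are of class $\mathcal D$.

If $\zeta\in G_{k-1}$, then each derivative of $U-U_k$ and of $F(U(\cdot),\cdot)$ at $\zeta$ is $O(\varepsilon_k^{1/2})$. Under the hypothesis of (a), induction gives $\zeta\in G_k$ for all $k$. This proves (a).

For (b), let $N$ be as in the statement. Suppose $\zeta\in G_{k-1}$ and $u=U_k-V$ has $\|u\|_0\le\varepsilon_k$. If $2N_k\le N$, then $\zeta\in G_k$. Let $u'$ be the part of $u$ outside $Q_{N_k+M_k}$. Then
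$$U_{k+1}-V=u'-B^+\big(F(V)+Lu'+O(\|u\|_0^2)\big).$$
Both $u$ and $Du$ are bounded in $\|\cdot\|_{\rho/2}$. So the right side is at most $\varepsilon_{k+1}$ in $\|\cdot\|_0$, provided $\varepsilon\le\varepsilon_k^2$. Stop at the first $k$ where one of the two provisos fails, and interpolate between $\|\cdot\|_0$ and $\|\cdot\|_{\rho/2}$. $\square$

*Remark.* Suppose $U_*$ is supported in $\{n_i=0\}$. With symmetric cutoffs, the construction commutes with $U_n\mapsto(-1)^{n_i}U_n$. Also $U(\zeta)$ is supported in $\{n_i=0\}$ whenever $U|_E$ is.

**Definition.** A *regular family* is a Lipschitz map $\omega\mapsto U$, in some $\|\cdot\|_\rho$, on a compact set $G$ of positive measure in a unit cube, such that for some $\Gamma$ and $\tau<\frac12$:

- $U$ solves (2.2);
- (DC) holds, and (R$_M$) holds for all scales $M\ge\Gamma$;
- all sites are $(\Gamma,\tau)$-solvable, with $E=\emptyset$.

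It is regular *up to $(N,\varepsilon)$* if $\|F\|_\rho\le\varepsilon$ and the other conditions hold for $|n|,M\le N$. A lower bound for $\operatorname{meas}G$ is counted among its constants.

**Corollary 3.2.** *Let $V$ be regular up to $(N,\varepsilon)$, where $N$ is large and $\varepsilon$ small in terms of the constants. Then there is a regular family $U$ on a subset of $G$, with constants depending only on the given ones, and $\|U-V\|_{\rho/4}\le C(\varepsilon+e^{-N^{1/3}})^{1/8}$.*

*Proof.* Restrict to a small cube of fixed size that carries a fixed portion of $G$. Apply Proposition 3.1 at a point of $G$ in it. For the parameter $\xi=\omega$, (T) is trivial. Choose $N_1$ so that Proposition 2.4 removes less than half of this portion.

By Proposition 3.1(b), $U$ inherits from $V$ all conditions up to $N_1$, with a slightly larger $\tau<\frac12$. Proposition 2.4 supplies the remaining ones. Proposition 3.1(a) shows that $U$ is a solution. $\square$

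## 4. Extraction of parameters

By the Galilean symmetry $u\mapsto e^{i(j_0\cdot x-|j_0|^2t)}u(t,x-2j_0t)$ we may assume $j_0=0$. Let $\Sigma$ be the finite set of $j\in\mathbb Z^d$ with $|j|=|j_k|$ for some $k\geq1$.

As in [FGL], write $u=a_0e^{i\alpha(t)}\tilde u$, where $\tilde u=(1-\|v\|_{L^2}^2)^{1/2}+v$ and $\int v=0$. Then (1.1) is equivalent to
$$i\dot v_j=\partial_{\bar v_j}\mathcal H,\qquad\mathcal H=\int|\nabla v|^2+\frac{a_0^{2p}}{p+1}\int|\tilde u|^{2p+2},$$
$$-\dot\alpha=\Lambda(v):=a_0^{2p}(1-\|v\|^2_{L^2})^{-1/2}\operatorname{Re}\int|\tilde u|^{2p}\tilde u.\tag{4.1}$$
The quadratic part of $\mathcal H$ is $\int|\nabla v|^2+2\mu(\operatorname{Re}v)^2$. It becomes $H_2=\sum\Omega_j|z_j|^2$ under the symplectic substitution
$$v_j=\tfrac12(\varrho_j+\varrho_j^{-1})(z_j-\beta_j\bar z_{-j}),\qquad\varrho_j=(1+2\mu/|j|^2)^{1/4}.\tag{4.2}$$

Let $\mathbb F$ be the field of functions of $\mu>0$ generated over $\mathbb Q$ by $\mu$ and the $\varrho_j$. Its elements are algebraic functions, so
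$$\textit{a nonzero element of }\mathbb F\textit{ has no zero or pole at a transcendental }\mu.\tag{4.3}$$
The distinct $\Omega_j$ have distinct branch points. So at our transcendental $\mu$, the numbers $1$, $\mu$ and the distinct $\Omega_j$ are rationally independent. In particular the resonant quartic monomials are $z_kz_l\bar z_{k'}\bar z_{l'}$ with $|k|=|k'|$ and $|l|=|l'|$.

**Lemma 4.1.** *There is an analytic symplectic map $v=\Psi(z)$ near $0$ in $\ell^1$, with linear part (4.2), commuting with translations and conjugation, such that*
$$\mathcal H\circ\Psi=\mathrm{const}+H_2+Z_\Sigma+Z_\perp+W+O(z^5).$$
*Here $Z_\Sigma$ and $Z_\perp$ consist of resonant quartic monomials with four, respectively two, indices in $\Sigma$. The term $W$ is quartic with at most one index in $\Sigma$. The Taylor coefficients of degree $r$ of $\Psi^{\pm1}$ and of $\mathcal H\circ\Psi-H_2$ are $O(C^r)$.*

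*Proof.* In a Poisson bracket, conservation of momentum determines the contracted index. So bounds $O(C^r)$ are preserved by the flow of a cubic or quartic polynomial with bounded coefficients. It suffices to bound below the divisors in two Birkhoff steps. Note that $\Omega_j-|j|^2\to\mu$.

Suppose a sequence of cubic divisors tends to 0. We may assume that each index is constant or tends to infinity. The limit is an integer relation among $1$, $\mu$ and the $\Omega_j$, in which the coefficients other than that of $1$ have odd sum. This is impossible.

Suppose nonzero quartic divisors with two indices in $\Sigma$ tend to 0. The other two indices must tend to infinity with opposite signs. So the first two contribute an integer, which must be 0. But $|\Omega_j-\Omega_{j'}|$ is either 0 or at least 1. $\square$

**Lemma 4.2.** *The coefficients of $Z_\Sigma$ belong to $\mathbb F$. As $\mu\to\infty$,*
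$$Z_\Sigma=-\varkappa\Big(\sum_{j\in\Sigma}|z_j|^4+o(1)\Big),\qquad\varkappa=\frac{(p+2)^2\mu}{12}.$$

*Proof.* Each coefficient is given by a finite rational formula, so it lies in $\mathbb F$. Since there are no cubic resonances, the resonant quartic terms are unchanged by symplectic maps tangent to the identity. We may therefore compute in the variables $u=a_0\sqrt{1+w}\,e^{i\vartheta}$. The map from $v$ to $w/2+i(\vartheta-\int\vartheta)$ is of this kind, and
$$\mathcal H=\int\frac{|\nabla w|^2}{4(1+w)}+(1+w)|\nabla\vartheta|^2+\frac{\mu}{p(p+1)}(1+w)^{p+1}.$$

Put $c=\sqrt{2\mu}$. In these variables
$$w_j=\varrho_j^{-1}(z_j+\bar z_{-j}),\qquad(\nabla\vartheta)_j=\tfrac12j\varrho_j(z_j-\bar z_{-j}),$$
with $\varrho_j^2\sim c/|j|$ and $\Omega_j=c|j|+|j|^3/2c+O(c^{-3})$. Thus the cubic coefficients are $O(c^{1/2})$ and the quartic ones are $O(1)$. A cubic divisor has size $c$, except for $z_kz_l\bar z_{k+l}$ and its conjugate with $k,l$ on a common ray from 0. For such a triad,
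$$\Delta=\Omega_{k+l}-\Omega_k-\Omega_l\sim\frac{3|k||l||k+l|}{2c}.$$

Two cubic monomials producing a resonant quartic one have opposite divisors and share an index. Their contribution is therefore $O(1)$ unless all indices lie on one ray. In that case the resonant monomial is a product of the actions $I_j=|z_j|^2$.

For the modes on a ray with unit vector $e$ we have $\nabla\vartheta\sim\frac c2we$. So their cubic Hamiltonian is asymptotic to $\frac{(p+2)c^2}{12}\int w^3$. The coefficient $g$ of a triad then satisfies $g^2/\Delta\sim4\varkappa$ if $k\ne l$, and $g^2/\Delta\sim\varkappa$ if $k=l$. Eliminating the triad produces, respectively,
$$-\frac{g^2}\Delta(I_kI_l-I_kI_{k+l}-I_lI_{k+l}),\qquad-\frac{g^2}\Delta(I_k^2-4I_kI_{2k}).$$
For $|k|<|l|$, the product $I_kI_l$ receives $-4\varkappa$ from the triad $(k,l,k+l)$ and $+4\varkappa$ from $(k,l-k,l)$. Only $-\varkappa I_k^2$ survives at order $\mu$. $\square$

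We now separate the amplitudes. Let $\eta$ be small and put
$$\eta_k=\eta^{(4\pi)^k},\qquad1\le k\le b+1.$$
Let $\mathcal O_l$ be the complex domain on which $z_{j_k}=I_k^{1/2}e^{i\phi_k}$, with $|I_k/\eta_k^2-1|<c$ and $|\operatorname{Im}\phi_k|<c$ for $k\le l$, and on which the remaining variables $z',\bar z'$ of $\mathbb C^\Sigma$ are less than $C\eta_{l+1}$. Here $c$ is again a small constant. We shrink these domains by constant factors as needed.

**Lemma 4.3.** *For $0\le l\le b$ there is an analytic symplectic map $\Phi$ on $\mathcal O_l$, with $D\Phi=\mathrm{Id}+o(1)$ as $\eta\to0$. It commutes with translations and conjugation and preserves each sum $\sum_{|j|=\mathrm{const}}|z_j|^2$. Moreover*
$$Z_\Sigma\circ\Phi=h(I)+\sum g_j(I)|z'_j|^2+\sum_{r\ge2}Z_r(I,z')+O(\eta_{b+1}^5),$$
*where the sums are finite, have the same symmetries, and satisfy:*

*(a) All coefficients are rational in $I_1,\dots,I_l$. The term $Z_r$ is homogeneous of degree $2r$, with coefficients $O(\eta_l^{4-2r})$.*

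*(b) As $\eta\to0$, $\nabla^2h$, $\nabla g_j$ and $Z_2$ converge uniformly to limits independent of $I$, with coefficients in $\mathbb F$. Divided by $\varkappa$, these limits tend to $-2\,\mathrm{Id}$, $0$ and $-\sum|z'_j|^4$ as $\mu\to\infty$.*

*Proof.* For $l=0$ only $Z_2$ is present, and this is Lemma 4.2. To pass to $l+1$, write $j_*,I_*,\phi_*,\eta_*$ for the quantities with index $l+1$, and expand in the remaining variables $z''$.

The sums of $|z'_j|^2$ with weights $1$, $j-j_*$ and $|j-j_*|^2$ are conserved. So the terms of degree at most 2 in $z''$ depend only on the actions. They give
$$h^{\rm new}=h+g_{j_*}I_*+c_*I_*^2+o(\eta_*^4),\qquad g_j^{\rm new}=g_j+c_jI_*+o(\eta_*^2).$$
Here $c_*,c_j\in\mathbb F$, with $c_*\sim-\varkappa$ and $c_j=o(\varkappa)$ as $\mu\to\infty$. Cauchy's estimate gives (b) for $h$ and $g_j$.

The terms of degree $r\ge3$ in $z''$ have coefficients $O(\eta_*^{4-r})$. We remove by Birkhoff steps those containing $e^{in\phi_*}$ with $n\ne0$. The divisors are
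$$\Delta=\Delta_0(I_1,\dots,I_l)+I_*(\Delta_1+o(1)),\qquad\Delta_1=2nc_*+\sum m_jc_j,$$
with integers $m_j$. Since $\Delta_1\sim-2n\varkappa$, (4.3) shows that $\Delta_1\ne0$ at our $\mu$.

The function $\Delta_0$ is rational. Because $4\pi$ is transcendental, $\Delta_0$ is either zero or asymptotic to a single monomial in $I_1^{\pm1},\dots,I_l^{\pm1}$, and $\Delta_0/I_*$ tends to $0$ or $\infty$. Thus $I_*/\Delta$ tends to $1/\Delta_1$ or to $0$.

Consequently the generators of degree $r$ have coefficients $O(\eta_*^{2-r})$, and the bounds $O(\eta_*^{4-r})$ persist. After finitely many steps the remainder is $O(\eta_{b+1}^5)$. The surviving terms are rational in the actions, and have even degree by conservation of mass.

The limit of the new $Z_2$ is the restriction of the old limit, plus products of two non-action coefficients divided by some $\Delta_1$. These products are $o(\varkappa)$, which completes (b). Finally the generators are $O(\eta_{l+2}^3/\eta_{l+1})$ on a domain of width at least $c\eta_{l+2}$ in every coordinate. So their Hessians are $o(1)$. $\square$

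Take $l=b$, and let $\mathsf B$ and $\mathsf g_j$ be the limits of $\nabla^2h$ and $\nabla g_j$. Regard $\mathbb Z^l$ as $\mathbb Z^l\times\{0\}\subset\mathbb Z^b$. By (b) and (4.3),
$$\det\mathsf B\ne0,\qquad\mathsf Bn\ne\mathsf g_j\quad(0\ne n\in\mathbb Z^b),\tag{4.4}$$
$$\max_{k<l}|(\mathsf Bn)_k|\ge c|n|\qquad(n\in\mathbb Z^l\cap\ker J,\ 2\le l\le b).\tag{4.5}$$
For (4.5), note that the map $n\mapsto((\mathsf Bn)_1,\dots,(\mathsf Bn)_{l-1},j_l\cdot Jn)$ on $\mathbb R^l$ has determinant asymptotic to $(-2\varkappa)^{l-1}|j_l|^2$.

## 5. Proof of Theorem 1

Put $s=\eta_{b+1}$, and let $I^0$ be a real point with $I^0_k$ near $\eta_k^2$. Introduce variables $w$ by
$$I_k=I_k^0+s^2y_k,\qquad w_{j_k}=(1+y_k)^{1/2}e^{i\phi_k},\qquad z_j=sw_j\ \text{ for the other }j.$$
Let $\Phi_0(w)$ be this substitution followed by $\Phi$, and put $v=\Psi(\delta\Phi_0(w))$. We shall fix $\eta$ first and then let $\delta\to0$.

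With $\gamma=(\delta s)^2$ and time $\gamma t$, the system in $w$ has the form (2.1). Here $\lambda_j=\Omega_j/\gamma$, plus $s^{-2}\partial_kh(I^0)$ if $j=j_k$, and plus $s^{-2}g_j(I^0)$ for the other $j\in\Sigma$. The perturbation is
$$P=P_\Sigma+s^{-4}(Z_\perp+W)\circ\Phi_0+O_\eta(\delta),$$
$$P_\Sigma=\tfrac12\nabla^2h(I^0)y\cdot y+\sum(\nabla g_j(I^0)\cdot y)|w'_j|^2+Z_2(I^0,w')+O(s).\tag{5.1}$$
These estimates hold on a fixed complex neighbourhood of the unit torus, so $r_0$ is independent of $\eta$ and $\delta$.

*Step 1: the modes in $\Sigma$.* Take $\mathcal Z=\Sigma$ and $P=P_\Sigma$. Without the term $O(s)$ there are, for $|y|\le c$, the exact solutions
$$V=\sum(1+y_k)^{1/2}\mathbf 1_{e_k},\qquad\omega=(\lambda_{j_k})_k+\nabla^2h(I^0)y,$$
and (2.3) holds. We require
$$s^2|n\cdot\omega|\ge\eta_{l-1}^3|n|^{-b}\qquad(0\ne n\in\mathbb Z^l\cap\ker J,\ 2\le l\le b).\tag{5.2}$$
By (4.5), for fixed $y$ the derivative of $s^2n\cdot\omega$ in some $I_k^0$, $k<l$, is at least $c|n|$ in modulus. This variable ranges over an interval of length at least $c\eta_{l-1}^2$. So (5.2) fails for a fraction $o(1)$ of the $I^0$. By Fubini's theorem we can fix $I^0$ so that it holds for all but a fraction $o(1)$ of the $y$.

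At $V$, without the term $O(s)$, $T^j(\theta)$ is block diagonal. The modes $j'\in\Sigma\setminus\{j_k\}$ give scalar blocks $\lambda_{j'}+\nabla g_{j'}\cdot y\mp(\theta+n\cdot\omega)$. For $j+Jn=0$, the sites $(n\pm e_k,\pm)$ give the block
$$\begin{pmatrix}K-\theta'&K\\K&K+\theta'\end{pmatrix},\qquad\theta'=\theta+n\cdot\omega,\quad K_{kl}=V_{e_k}V_{e_l}\partial_k\partial_lh(I^0).$$
Its inverse is $O(|\theta'|^{-1}+|\theta'|^{-2})$. This gives (R$_M$).

By (4.4), on a fixed portion of the $y$ both (DC) and the inequalities
$$|\lambda_{Jn}+\nabla g_{Jn}\cdot y-n\cdot\omega|\ge c|n|^{-b},\qquad Jn\in\Sigma\setminus\{j_k\},$$
hold. On the sites $e_k$ we have $L=2K$, which is invertible. So all sites are solvable.

With the term $O(s)$ restored, $V$ is regular up to $(|\log s|^3,Cs)$. For small $\eta$, Corollary 3.2 gives a regular family $V'=V+O(s^{1/8})$ satisfying (5.2), with constants independent of $\eta$ and $\delta$. Since $s^{1/8}=o(\eta_b)$ and $D\Phi=\mathrm{Id}+o(1)$, the corresponding tori satisfy, in some fixed norm $\|\cdot\|_\rho$,
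$$\partial_{\phi_k}\Phi_0(w(\phi))=i(I_k^0)^{1/2}e^{i\phi_k}\mathbf 1_{j_k}+o(\eta_k).\tag{5.3}$$

*Step 2: the modes outside $\Sigma$.* Now take $\mathcal Z=\mathbb Z^d\setminus\{0\}$ and extend $V'$ by zero. The terms $Z_\perp$ and $W$ are of degree 2 and at least 3 in the new variables, and $Z_\perp$ is a Hermitian form in them. So
$$F(V')=O_\eta(\delta),\qquad T=T_\Sigma\oplus T_+\oplus T_-+O_\eta(\delta),$$
where $T_\pm$ act on sites of one sign. We prove (R$_N$) for $T_+$. The proof for $T_-$ is the same.

Work with $s^2T_+$ and the variable $s^2\theta$. This operator satisfies (2.3) with $\gamma=\delta^2$, and its convolution part $A$ is bounded uniformly in $\eta$ and $\delta$. So Lemma 2.2 applies uniformly. Since $\theta$ now enters as a multiple of the identity,
$$\{\theta:\ell_N<t\}\ \text{ lies in }CN^b\text{ intervals of length }2t.\tag{5.4}$$

Let $A_l$ keep only the entries with $n-n'\in\mathbb Z^l$, and let $T_l$ be the corresponding operator on $\mathbb Z^l$. It also satisfies (5.4). By (5.3), $\|A_{l+1}-A_l\|_0\le C\eta_{l+1}$.

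We claim that for some $M_l\le|\log\eta|^C$ and every $j$, the pair $(j,\theta)$ is $(M_l,\eta_l^{-5},\frac14)$-regular for $T_l$ outside $CM_l^b$ intervals of length $2\eta_l^4$.

For $l=1$, $J$ is injective, and the claim follows from Lemma 2.2 and (5.4). Assume it for $l$. As $\eta_{l+1}\eta_l^{-5}\to0$, the same pairs are regular for $T_{l+1}$ with $\tau=\frac12$. By (5.2), each exceptional interval accounts for at most one site in each fibre of $J$, in a box of size $|\log\eta|^C$ in $\mathbb Z^{l+1}$. Lemma 2.2 with $t=\eta_{l+1}^4$, together with (5.4), gives the claim for $l+1$.

Starting from the claim for $l=b$, the same argument gives (D$_N$) for $|\log\eta|^C\le N\le1/\eta$. For larger $N$ we obtain (D$_N$) inductively from (D$_M$), (5.2) and (5.4), with $M\approx(\log N)^{C'}$ and $C'$ large. With (5.4) this gives (R$_N$) for all large $N$, with constants independent of $\delta$.

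Fix $\eta$. If $Jn\notin\Sigma\cup\{0\}$, then $\Omega_{Jn}\ne\sum n_k\Omega_{j_k}$. So the diagonal entry of $L$ at $n$ tends to infinity as $\delta\to0$, and $n$ becomes solvable. Thus for each $N$ and all small $\delta$, $V'$ is regular up to $(N,C\delta)$ for the full system, with constants independent of $N$ and $\delta$. Corollary 3.2 gives a regular family $U=V'+o(1)$.

*Step 3: return to (1.1).* Let $v(\phi)=\Psi(\delta\Phi_0(w(\phi)))$ be the resulting torus. Put
$$\mathcal U=a_0\Big[(1-\|v\|_{L^2}^2)^{1/2}+\sum_jv_j\Big],\qquad\nu=\gamma\omega,\qquad a_k=\tfrac12a_0\delta(I^0_k)^{1/2}(\varrho_{j_k}+\varrho_{j_k}^{-1}).\tag{5.5}$$
Then (4.2) and (5.3) give (1.2), if $\eta$ and then $\delta$ are small. Also $\mathcal U\to a_0$ and $\nu_k\to\Omega_{j_k}$.

The function $\Lambda(v(\phi))$ in (4.1) has spectrum in $\ker J$. Let $\omega_0=a_0^{2p}+O(\delta^2)$ be its mean, and let $\psi$ be the mean zero solution of $\nu\cdot\partial\psi=\Lambda-\omega_0$. By (DC) the divisors are at least $c\delta^2|n|^{-\Gamma}$.

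The quadratic part of $\Lambda\circ\Psi$ is $\sum c_j|z_j|^2+\operatorname{Re}\sum c'_jz_jz_{-j}$, with bounded coefficients depending only on $|j|$. On the torus of Step 1 the first sum is constant, since $H_2+Z_\Sigma$ conserves it. There also $\frac d{dt}(z_jz_{-j})=-2i\Omega_jz_jz_{-j}+O(\delta^4)$. The true torus differs from that one by $o(\delta)$. Hence
$$\Lambda=\mathrm{const}+\nu\cdot\partial\,O(\delta^2)+o(\delta^2),$$
and $\psi=o(1)$ after decreasing $\rho$.

Finally, take a compact set of positive measure on which $(1,\nu)$ is rationally independent. Let $\mathcal G$ be the support of Lebesgue measure restricted to it. Undoing the Galilean transformation completes the proof. $\square$

## 6. Proof of Theorem 2

We keep the Hamiltonian of sect. 5, with $\eta$ and $\delta$ fixed, and enlarge $J$.

**Proposition 6.1.** *Let $d\ge2$, and let $U^0$ be a regular family on $G\subset\mathbb R^b$. One can append $g\in\{1,2\}$ columns to $J$ and find a regular family $U$ on a subset of $G\times\mathbb R^g$ with the following properties.*

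*(a) For each $i\le g$, $U$ has a nonzero coefficient at some point $(n_i,e_i)\in\mathbb Z^b\times\mathbb Z^g$.*

*(b) $U$, $\psi$ and $\omega_0$ are as close as we wish to their previous values, in the norm $\sum|U_x|e^{|\hat Jx|^{1/3}}$, where $\hat J$ is the enlarged matrix.*

*Proof.* Fix $\mathbf v_1,\mathbf v_2\in\mathbb R^d$ with algebraically independent coordinates. Append two lattice points $k_i=h\mathbf v_i+O(1)$, where $h\to\infty$. Write $x=(n,m)\in\mathbb Z^b\times\mathbb Z^2$, and write the new frequencies as $\lambda_{k_i}+\theta_i$. We work near a density point $\omega_*$ of $G$. Until Step 4, constants are independent of $h$.

*Step 1: the equations for the new frequencies.* For fixed $x$, $\gamma$ times the diagonal entry is
$$h^2\Big(|m_1\mathbf v_1+m_2\mathbf v_2|^2-\sum m_i|\mathbf v_i|^2\Big)+O(h).$$
For $m=e_i$ it is $2h\mathbf v_i\cdot Jn+O(1)$. So the entry tends to infinity unless $m=0$, or $m=e_i$ and $Jn=0$. Call the sites where it tends to infinity *fast*.

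At $U^0$ the linearization couples $m$ only to $\pm m$. On $\ker J\times\{e_i\}$ it is
$$L_i=\sqrt{-1}\,\omega\cdot\partial+\mathcal V_i-\theta_i,$$
where $\mathcal V_i=\partial_{w_{k_i}}\partial_{\bar w_{k_i}}P(w(\phi))$ is real and even, with spectrum in $\ker J$. Let $\bar\theta_i(\omega)$ be its mean. By (DC), solve $\omega\cdot\partial\chi_i=\mathcal V_i-\bar\theta_i$ with $\chi_i$ odd. At $\theta=\bar\theta$, multiplication by $f_i=e^{\sqrt{-1}\chi_i}$ conjugates $L_i$ to $\sqrt{-1}\,\omega\cdot\partial$.

The function $f_i$ has real coefficients and $L^2$ norm 1. It is bounded and Lipschitz in $\omega$ in a Gevrey norm. So there is a bounded $n_i\in\ker J$ with $|f_{i,n_i}|\ge c$ near $\omega_*$. Put $x_i=(n_i,e_i)$, $E=\{x_1,x_2\}$ and $U_{x_i}=s_i$.

At $(U^0,\omega,\bar\theta)$, each fixed site off $E$ is solvable for large $h$, with a fixed $\Gamma$. For $m=0$ and for fast sites this is clear. For $(n,e_i)$ with $Jn=0$, solve
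$$L_ig=\mathbf 1_n-(f_{i,n}/f_{i,n_i})\mathbf 1_{n_i},\qquad g_{n_i}=0.$$
The conjugation gives $|g_{n'}|\le C(1+|n|)^Ce^{-c|n-n'|^{1/2}}$. Truncate $g$, and cancel the error at nearby fast sites by dividing by their diagonal entries.

Apply Proposition 3.1 at $U^0(\omega_*)$, with parameters $(\omega,\theta,s)$, where now $s=(s_1,s_2)$. By the remark following it, the two remaining equations have the form $F_{x_i}=s_iq_i$, where $q$ is of class $\mathcal D$ and even in each $s_i$.

Let $\omega\in G$. At $(\omega,\bar\theta,0)$, Proposition 3.1(b) shows that $U=U^0+o(1)$, and that the equations off $E$ may be differentiated with errors $o(1)$. In particular $\partial_\theta U=o(1)$, by solvability. The fast components of all derivatives of $U$ are $o(1)$. Thus on $\ker J\times\{e_i\}$,
$$L_i\partial_{s_i}U=q_i\mathbf 1_{n_i}+o(1).$$
Pairing with $f_i$ gives $q_i=o(1)$, and then $\partial_{s_i}U=f_i/f_{i,n_i}+o(1)$. Differentiating in $\theta$ and pairing again gives
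$$\partial_\theta q=-\operatorname{diag}(f_{i,n_i}^{-2})+o(1).$$
So on a neighbourhood of fixed size, $q=0$ has a solution $\theta=\Theta(\omega,s)$. It is of class $\mathcal D$, even in each $s_i$, and $\Theta(\omega,0)=\bar\theta(\omega)+o(1)$ on $G$.

*Step 2: excision at $s=0$.* Let $\hat\omega(\omega,s)$ be the full frequency vector. The derivatives of $\Theta$ are bounded. So for a small $c$ and large $h$:

- If $|m|\le c|n|$, then $|\partial_{\omega_i}(x\cdot\hat\omega)|\ge|x|/2$ for some $i$.
- If $|m|>c|n|$, then $|\hat Jx|\ge c'h|x|$, since $\mathbf v_1$ and $\mathbf v_2$ are linearly independent.

Thus (T) holds with the old frequencies as the only parameters.

At $U^0$, a site $x$ is regular whenever the pair $(\hat Jx,x\cdot\hat\omega)$ is regular for the old operator. By Proposition 3.1(b), $U^0$ has an extension of class $\mathcal D$. Apply Proposition 2.4(b) to the old operator and to these pairs, for $x$ of the first kind, with $N_1$ large and independent of $h$. The sites $|x|\ge N_1$ of the second kind have large diagonal entries. The sites $|x|<N_1$ were treated in Step 1.

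The vectors of $\ker\hat J$ with $m\ne0$ are long and of the first kind, so (DC) for them costs measure $o(1)$. For large $h$ we therefore obtain a compact set $G_1\subset G$ of positive measure on which (DC) holds and all sites off $E$ are solvable. Condition (R$_M$) is inherited from $U^0$.

By Proposition 3.1, for $\omega\in G_1$ the function $s\mapsto U(\omega,\Theta(\omega,s),s)$ equals $U^0$ at $s=0$, and solves all the equations to infinite order there.

*Step 3: the twist.* Write
$$\Theta_i(\omega,s)=\Theta_i(\omega,0)+\tau_{i1}s_1^2+\tau_{i2}s_2^2+O(|s|^4).$$
We claim that for large $h$,
$$\tau_{11}\ne\tau_{21}\quad\text{and}\quad\tau_{12}\ne\tau_{22}\quad\text{on }G_1.\tag{6.1}$$

Take any sequence $h\to\infty$, with points $\omega\in G_1$, and pass to $\mathcal U$ by (5.5). As a formal series in $s$ it satisfies
$$(|\hat Jx|^2-\gamma x\cdot\hat\omega)\mathcal U_x+(|\mathcal U|^{2p}\mathcal U-\Lambda\mathcal U)_x=0,$$
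where $\Lambda$ is real with spectrum in $\ker\hat J$. Each Taylor coefficient is bounded in a Gevrey norm, uniformly in $h$. So along a subsequence all of them converge, and their fast components tend to 0. The limit is
$$\mathcal U=W_0(\phi)+W_1(\phi)e^{\sqrt{-1}\phi_{b+1}}+W_2(\phi)e^{\sqrt{-1}\phi_{b+2}},$$
where $W_1$, $W_2$ and $\Lambda$ have spectrum in $\ker J$.

Let $[\cdot]$ be the projection onto that spectrum. For $\{i,i'\}=\{1,2\}$, expanding $|\mathcal U|^{2p}\mathcal U$ gives
$$(\mu+\gamma\Theta_i)W_i=\sqrt{-1}\,\nu\cdot\partial W_i+\big(Y+Q(|W_i|^2+2|W_{i'}|^2)+O(|s|^4)\big)W_i,$$
$$Y=(p+1)[|W_0|^{2p}]-\Lambda,\qquad Q=\tfrac12p^2(p+1)[|W_0|^{2p-2}].$$
The coefficient of $W_i$ is real. By (DC), $|W_i|^2$ is therefore constant in $\phi$. By parity $W_i$ is divisible by $s_i$, so $|W_i|^2=s_i^2(c_i+O(|s|^2))$. Here $c_i>0$, because $U_{x_i}=s_i$ is recovered from $\mathcal U$ through $\Psi^{-1}$, with bounds independent of $h$.

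Divide the equation by $W_i$ and average over $\phi$. The mean of the logarithmic derivative does not depend on $s$. Subtracting the two equations cancels $Y$:
$$\gamma(\Theta_2-\Theta_1)=\mathrm{const}+\Big(\int Q|_{s=0}\Big)(c_1s_1^2-c_2s_2^2)+O(|s|^4).$$
Since $\int Q|_{s=0}>0$, this proves (6.1).

By (6.1), at each point of $G_1$ one of $\tau_{11}$, $\tau_{22}$, $\det(\tau_{ii'})$ is nonzero. Indeed, if both diagonal entries vanish, both off-diagonal entries do not.

*Step 4: opening the new modes.* Fix a large $h$. Shrink $G_1$, keeping positive measure, so that one of these three minors stays away from 0.

For each small $s$, apply Proposition 2.4 on $\mathbb Z^{b+2}$, with parameter $\omega$. Condition (T) was checked in Step 2. For any $N_1$, the conditions up to $N_1$ hold on $G_1$ for small $s$, by continuity. So for every small $s$, on at least half of $G_1$, (DC) and (R$_M$) hold and all sites off $E$ are solvable, with uniform constants. By Proposition 3.1(a) we have solutions. These conditions define a closed set of $(\omega,s)$.

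If the minor is the determinant, take $g=2$ and $s_1,s_2>0$. If it is $\tau_{11}$, take $g=1$, $s_1>0$ and $s_2=0$; the case of $\tau_{22}$ is symmetric. When $s_2=0$, $U$ is supported in $\{m_2=0\}$, where the equations do not involve $\theta_2$, and all the conditions restrict to that block.

In each case $(\omega,s_i)_{i\le g}\mapsto(\omega,\Theta_i)_{i\le g}$ is a local diffeomorphism. So we may use the $b+g$ frequencies as parameters, on a compact set of positive measure.

It remains to prove solvability with $E=\emptyset$. By Proposition 3.1(a), the full linearization maps $\partial_{s_i}U$ to $\sum_{i'\le g}s_{i'}\partial_{s_i}q_{i'}\mathbf 1_{x_{i'}}$. The $g\times g$ matrix $\partial_sq=-\partial_\theta q\,\partial_s\Theta$ is invertible. So each $\mathbf 1_{x_i}$ has an exact preimage with Gevrey decay, which we truncate.

For the other sites $x$, the additional error on $E$ tends to 0 as $|x|\to\infty$. For the finitely many remaining $x$, we cancel it with these preimages and enlarge $\Gamma$. The family is therefore regular.

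Finally $U_{x_i}=s_i\ne0$, and $U-U^0=O(|s|)$ in a fixed norm $\|\cdot\|_\rho$. For fixed $h$ this norm dominates the one in (b). The constant in (DC) is uniform in $s$, so $\psi$ and $\omega_0$ converge as well. $\square$

*Proof of Theorem 2.* Start from the family of sect. 5, restricted to an arbitrarily small neighbourhood of the given $\nu\in\mathcal G$. Apply Proposition 6.1 repeatedly. At each stage, pass to a compact set of positive measure on which 1 and the frequencies $\nu_k$ are rationally independent. Make the changes so small that their sum is arbitrarily small, and that the coefficients at $e_1,\dots,e_b$ and at all the points $(n_i,e_i)$ stay away from 0.

The inverse limit of these nonempty compact sets is nonempty. Choose a point of it. The functions $e^{i\psi}\mathcal U$ converge uniformly on $\mathbb T^{\mathbb N}$ in the norm of Theorem 2, and $\omega_0$ converges. Including the overall phase, we obtain a continuous map of $\mathbb T^{\mathbb N}$ which takes a linear flow to solutions of (1.1). Its image is arbitrarily close to $\mathcal T_\nu$.

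This map is injective. Suppose two points, with angles $\phi$ and $\phi'$, have the same image. By uniqueness of smooth solutions, $w(\phi-\nu t)=w(\phi'-\nu t)$ for all $t$. The numbers $x\cdot\nu$ are distinct, so $e^{ix\cdot(\phi-\phi')}=1$ whenever $U_x\ne0$. These $x$ generate the lattice, so $\phi=\phi'$. The overall phases then agree too. $\square$

## References

[BGR] J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.

[BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.

[BB] M. Berti, P. Bolle, *Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential*, J. Eur. Math. Soc. 15 (2013).

[BCP] M. Berti, L. Corsi, M. Procesi, *An abstract Nash–Moser theorem and quasi-periodic solutions for NLW and NLS on compact Lie groups and homogeneous manifolds*, Comm. Math. Phys. 334 (2015).

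[B1] J. Bourgain, *Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schrödinger equations*, Ann. of Math. 148 (1998).

[B2] J. Bourgain, *Green's function estimates for lattice Schrödinger operators and applications*, Ann. of Math. Studies 158, 2005.

[B3] J. Bourgain, *Construction of approximative and almost periodic solutions of perturbed linear Schrödinger and wave equations*, Geom. Funct. Anal. 6 (1996).

[CW] W. Craig, C. E. Wayne, *Newton's method and periodic solutions of nonlinear wave equations*, Comm. Pure Appl. Math. 46 (1993).

[FGL] E. Faou, L. Gauckler, C. Lubich, *Sobolev stability of plane wave solutions to the cubic nonlinear Schrödinger equation on a torus*, Comm. Partial Differential Equations 38 (2013).

[GXY] J. Geng, X. Xu, J. You, *An infinite dimensional KAM theorem and its application to the two dimensional cubic Schrödinger equation*, Adv. Math. 226 (2011).

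[KaP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[K] H. Komatsu, *The implicit function theorem for ultradifferentiable mappings*, Proc. Japan Acad. 55 (1979).

[KP] S. Kuksin, J. Pöschel, *Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schrödinger equation*, Ann. of Math. 143 (1996).

[L] B. Ya. Levin, *Lectures on entire functions*, Amer. Math. Soc., 1996.

[P] J. Pöschel, *On the construction of almost periodic solutions for a nonlinear Schrödinger equation*, Ergodic Theory Dynam. Systems 22 (2002).

[PP1] C. Procesi, M. Procesi, *A KAM algorithm for the resonant non-linear Schrödinger equation*, Adv. Math. 272 (2015).

[PP2] M. Procesi, C. Procesi, *Reducible quasi-periodic solutions for the non linear Schrödinger equation*, arXiv:1504.00564.

[W1] W.-M. Wang, *Quasi-periodic solutions of the Schrödinger equation with arbitrary algebraic nonlinearities*, arXiv:0907.3409.

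[W2] W.-M. Wang, *Energy supercritical nonlinear Schrödinger equations: quasiperiodic solutions*, Duke Math. J. 165 (2016).
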